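\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prob}[Thm]{Problem}
\newtheorem{mainThm}{Theorem}
\renewcommand{\themainThm}{\Alph{mainThm}}
\newtheorem{mainCor}[mainThm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\GC{\mathcal{GC}}
\def\calC{\mathcal{C}}
\def\calH{\mathcal{H}}
\def\calM{\mathcal{M}}
\def\calZ{\mathcal{Z}}
\def\frg{\mathfrak{g}}
\def\bG{\mathbf{G}}
\def\Diff{\mathrm{Diff}}
\def\Emb{\mathrm{Emb}}
\def\Top{\mathrm{Top}}
\def\fr{\mathrm{fr}}
\def\wt{\mathrm{wt}}
\def\dist{\mathrm{dist}}
\DeclareMathOperator*{\holim}{holim}

\begin{document}

\title[Graph homology and even-dimensional disks]{Kontsevich Graph Homology and Diffeomorphisms of Even-Dimensional Disks}
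\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We express all rational homotopy groups of $B\mathrm{Diff}_\partial(D^{2k})$, for every $2k\geq 6$, in terms of graph homology. They consist of the whole homology of the Kontsevich graph complex, detected by configuration space integrals, together with one class in each degree of a Pontryagin--Weiss class. In particular, graph homology of every excess is realized by disk bundles over spheres in all these dimensions. The case $2k=4$ remains open.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}

Kontsevich (\cite{Kon}) used integrals over configuration spaces to turn cocycles of a graph complex into characteristic classes of framed disk bundles. One would like to know whether all of these classes are nonzero, and how much of the rational homotopy of the diffeomorphism group they account for. We answer both questions in all even dimensions $d=2k\geq 6$.

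We use the notation of \cite{BW}. The graph complex $\GC$ is spanned over $\Q$ by finite connected graphs $\Gamma$ with all valences at least $3$ and with an ordering of the edges. Reordering the edges multiplies a graph by the sign of the permutation. The \emph{degree} of $\Gamma$ is $n=|E(\Gamma)|-|V(\Gamma)|$ and its \emph{excess} is $m=2|E(\Gamma)|-3|V(\Gamma)|$. The differential sums over the ways to split a vertex in two, so it preserves $n$ and lowers $m$ by one. Put
\[ \calH_i=\bigoplus_{(2k-3)n+m=i}H_{n,m}(\GC). \]
Let $B\Diff^\fr_\partial(D^{2k})$ be the base point component of the classifying space of vertically framed $D^{2k}$-bundles that are standard along the boundary. Evaluating Kontsevich's classes on spheres gives a linear map
\[ Z\colon \pi_i(B\Diff^\fr_\partial(D^{2k}))\otimes\R\longrightarrow \calH_i\otimes\R. \]

Watanabe (\cite{Wa}) proved by surgery on 3-valent graphs that the excess $0$ component of $Z$ is onto for $2k\geq 4$. Botvinnik and Watanabe extended the surgery to higher valence, in dimensions that grow with the excess.

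\begin{Thm}[\cite{BW}]\label{thm:BW}
If $\mu\geq 1$ and $2k\geq 2\mu^2+8\mu+10$, then 3-valent graph surgery extends to a chain map $\overline\phi$ from the part of $\GC$ of excess at most $\mu$ to $S_*(B\Diff^\fr_\partial(D^{2k});\Q)$.
\end{Thm}

They announce that $\overline\phi$ is injective on homology in excess less than $\mu$. For one cycle of excess $2$, the five-spoked wheel cycle, they show that the resulting class of degree $8k-10$ is rationally spherical when $k\geq 17$. In the opposite direction, the best upper bound is due to Kupers and Randal-Williams.

\begin{Thm}[\cite{KRW3,KRW4}]\label{thm:bands}
Let $2k\geq 6$, and suppose that $i$ lies in none of the bands $[2n(k-2)-1,\,2n(k-1)+1]$, $n\geq 2$. Then $\pi_i(B\Diff_\partial(D^{2k}))\otimes\Q$ is $\Q$ if $i\geq 2k-1$ and $i\equiv 2k-1 \pmod 4$, and is zero otherwise.
\end{Thm}

These copies of $\Q$ are the Pontryagin--Weiss classes (\cite{We}). Krannich and Kupers (\cite{KK}) showed that such classes are present inside the bands as well. For fixed $k$, the bands cover all but finitely many degrees. Our main result has no restriction on the excess and no excluded bands.

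\begin{mainThm}[Main Theorem]\label{thm:main}
Let $2k\geq 6$ and $i\geq 2$. The map
\[ Z\colon \pi_i(B\Diff^\fr_\partial(D^{2k}))\otimes\R\longrightarrow \calH_i\otimes\R \]
is surjective. Its kernel is one-dimensional if $i\equiv 2k-1\pmod 4$, and is zero otherwise.
\end{mainThm}

\begin{mainCor}\label{cor:unframed}
For $2k\geq 6$ and $i\geq 2$,
\[ \pi_i(B\Diff_\partial(D^{2k}))\otimes\Q\;\cong\;\calH_i\oplus
\begin{cases}\Q & (i\geq 2k-1,\ i\equiv 2k-1 \bmod 4),\\ 0 & (\text{otherwise}).\end{cases} \]
\end{mainCor}

The remaining group $\pi_1(B\Diff_\partial(D^{2k}))$ is the finite group of homotopy $(2k+1)$-spheres. Corollary~\ref{cor:unframed} is the answer suggested in even dimensions by Randal-Williams (\cite[\S3.3]{RW}) on the basis of a comparison with automorphisms of the little disks operad. We do not use that comparison.

\begin{mainCor}\label{cor:chain}
For every $2k\geq 6$ there is a chain map
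\[ \phi\colon \GC\to S_*(B\Diff^\fr_\partial(D^{2k});\Q), \]
sending bidegree $(n,m)$ to degree $(2k-3)n+m$, with the following properties. The map $\phi_*$ is injective on homology, every nonzero class in its image is detected by a Kontsevich class, and its image lies in that of the rational Hurewicz map.
\end{mainCor}

Unlike $\overline\phi$, the map $\phi$ is not given by explicit surgeries, and we do not claim that the two agree.

\begin{mainCor}\label{cor:wheel}
For every $k\geq 3$ we have $\pi_{8k-10}(B\Diff_\partial(D^{2k}))\otimes\Q\cong\Q$. More generally, the weight $n+1$ part of the Grothendieck--Teichm\"uller Lie algebra $\mathfrak{grt}_1$ embeds in $\pi_{(2k-2)n-2}(B\Diff_\partial(D^{2k}))\otimes\Q$.
\end{mainCor}

\subsection{A cube of Torelli spaces}

From now on $d=2k\geq 6$, and cohomology has real coefficients unless we say otherwise. For a simplicial set $T$, we write $A^*(T)$ for the algebra of compatible smooth forms on its simplices.

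Fix positive integers $r\geq 2$, $g$ and $w$, and write $[r]=\{1,\ldots,r\}$. For $S\subset[r]$, let $W_S$ be a disk to which one copy of $(S^k\times S^k)^{\#g}$ has been added for each element of $S$. Put $H_S=H^k(W_S)$, and let $T_S$ be the classifying space of framed $W_S$-bundles with trivial monodromy on $H_S$. Precise models are given in \S\ref{ss:cube}. The $T_S$ form a cubical diagram with $T_\emptyset\simeq B\Diff^\fr_\partial(D^d)$. We deduce Theorem~\ref{thm:main} from three statements about it.

\begin{Thm}[Disjunction]\label{thm:disj}
Put $\lambda=r(k-2)-2k+3$. The map $T_\emptyset\to\holim_{S\neq\emptyset}T_S$ is an isomorphism on $\pi_j$ for $2\leq j<\lambda$.
\end{Thm}

In \S\ref{s:graphs} we define a commutative differential graded algebra $\calC_w(H_S)$. It is freely generated by connected graphs of weight at most $w$ with legs labelled by $H_S$. The algebra $\calC_w(0)$ is generated by a truncation of the dual of $\GC\otimes\R$.

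\begin{Thm}[Compatible integrals]\label{thm:integrals}
There are maps of differential graded algebras $I_S\colon \calC_w(H_S)\to A^*(T_S)$ that commute strictly with the restriction maps for $S\subset S'$ and have the following properties.
\begin{enumerate}
\item The graph with one vertex, no edges, and legs labelled by $a_1,\ldots,a_j$ is sent to a representative of the class $\kappa(a_1,\ldots,a_j)$ of \S\ref{ss:stable}.
\item The map $I_\emptyset$ sends graph cocycles to their Kontsevich classes.
\end{enumerate}
\end{Thm}

\begin{Thm}[Stable comparison]\label{thm:stable}
Fix $r$ and $w$, and let $g$ be sufficiently large. There are closed forms $\sigma_j\in A^{4j-d-1}(T_{[r]})$, one for each $j$ with $0<4j-d\leq w+2$, such that for every $S\neq\emptyset$ the map
\[ \calM_S:=\calC_w(H_S)\otimes\Lambda[\sigma_j]\longrightarrow A^*(T_S) \]
is an isomorphism on cohomology in degrees at most $w$.
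\end{Thm}

Thus the integrals compute the real homotopy groups at every vertex of the cube except the initial one. Theorem~\ref{thm:disj} and its algebraic analogue then force them to do so at the initial vertex too.

Several ingredients are due to others. Theorem~\ref{thm:disj} is a direct consequence of the multiple disjunction theorem of Goodwillie and Klein (\cite{GK}). The idea of recovering the disk from connected sums in this way is not ours; to our recollection it comes from the work of Krannich, Kupers and Randal-Williams surveyed in \cite{RW}. Graph complexes with legs labelled by cohomology classes, and their integrals, are due to Campos and Willwacher (\cite{CW}). Prigge (\cite{Pr}) constructed such integrals for framed bundles with closed fibers. The stable cohomology of these complexes was computed by Felder, Naef and Willwacher (\cite{FNW}), and that of Torelli spaces by Kupers and Randal-Williams. Localizing an integral by normalizing the propagator and counting degrees is a method of Kuperberg--Thurston and Lescop (\cite{KT,Les}), also used in \cite{Wa}. The main new step is the construction of propagators for which the integrals are compatible with the entire cube.

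\subsection{Organization of the paper}

Section~\ref{s:prelim} recalls the cohomology of Torelli spaces, constructs the cube, and proves Theorem~\ref{thm:disj}. Section~\ref{s:graphs} treats graphs with legs. The propagators are constructed in Section~\ref{s:prop}. Theorems~\ref{thm:integrals} and~\ref{thm:stable} are proved in Section~\ref{s:int}, and the main results in Section~\ref{s:proof}. Section~\ref{s:concluding} lists what remains open.

\section{Preliminaries on Torelli spaces}\label{s:prelim}

\subsection{Stable cohomology}\label{ss:stable}

Choose any framing of $W_{g,1}=D^d\#(S^k\times S^k)^{\#g}$. Let $X$ be the corresponding component of the classifying space of framed $W_{g,1}$-bundles that are standard along the boundary, and let $\pi\colon E\to X$ be the universal bundle. Put $H=H^k(W_{g,1})$, and identify $H$ with its dual by the intersection form. Let $\bG$ be the isometry group of this form and $G\subset\bG$ the image of $\pi_1(X)$. The \emph{framed Torelli space} $T$ is the homotopy fiber of $X\to BG$.

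Since $H^j(W_{g,1},\partial)=0$ for $j<k$, there is a unique class $\epsilon\in H^k(E,\partial E;H^\vee)$ that restricts on a fiber to the identity of $H$. Let $P$ be a partition of a finite set $J$ into blocks of size at least $2$. Multiplying the classes $\pi_!(\epsilon^{b})$, one for each block of size $b$, gives a class $\kappa_P\in H^*(X;H^{\otimes J})$. A block of size $2$ contributes the intersection form. Over $T$ the class $\epsilon$ has components $\epsilon_a$ for $a\in H$, and we put
\[ \kappa(a_1,\ldots,a_j)=\pi_!(\epsilon_{a_1}\cdots\epsilon_{a_j})\in H^{k(j-2)}(T). \]
This is $G$-equivariant in $a_1\otimes\cdots\otimes a_j$.

\begin{Thm}[Kupers--Randal-Williams, Borel]\label{thm:input}
Fix $N$ and $\ell$. The following hold for all sufficiently large $g$.
\begin{enumerate}
\item The group $G$ has finite index in $O_{g,g}(\Z)$ if $k$ is even, and in $Sp_{2g}(\Z)$ if $k$ is odd. The space $T$ is nilpotent, and each $H^q(T)$ is a finite-dimensional algebraic representation of $G$.
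\item For $q\leq N$, every irreducible summand of $H^q(T)$ occurs in $H^{\otimes j}$ for some $j\leq 3q$.
\item For $|J|\leq\ell$, the classes $\kappa_P$ form a basis of $H^*(X;H^{\otimes J})$ in degrees at most $N$.
\item For $|J|\leq \ell$, in degrees at most $N$,
\[ H^*(G;H^{\otimes J})=\R[x_j\mid 4j>d]\otimes(H^{\otimes J})^{\bG},\qquad \deg x_j=4j-d. \]
The $x_j$ are rational classes compatible with stabilization in $g$.
\end{enumerate}
\end{Thm}

Part (1) is proved in \cite[\S8]{KRW2}. Parts (2) and (3) are contained in the calculations of \cite[\S4]{KRW3}, which adapt \cite{KRW1} to framings and rest on \cite{GRW}; see also \cite[Theorem~5.2]{KRW4}. Indeed, those calculations express $H^*(T)$ stably in terms of trivial representations and products of the classes $\kappa(a_1,\ldots,a_j)$ with $j\geq 3$, which gives (2). Part (4) is Borel's theorem (\cite{Bor}; see \cite[\S2]{KRW1}).

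We need these results in a form that is natural under stabilization. Put
\[ \mathcal K=\prod_{0<4j-d\leq w+2}K(\Q,4j-d), \]
and map $BG$ to $\mathcal K$ by the classes $x_j$. For $g$ large, the composite $X\to\mathcal K$ is null-homotopic by (3) with $J=\emptyset$. Choose a null-homotopy. Comparing it with the canonical null-homotopy over $T$ gives a map $T\to\Omega\mathcal K$, and hence classes $\sigma_j\in H^{4j-d-1}(T)$.

\begin{Lem}\label{lem:torelli}
Let $g$ be large compared with $w$, and let $|J|\leq 3w$. For any choice of null-homotopy, the $\sigma_j$ are $G$-invariant, and in degrees at most $w$ the space $(H^*(T)\otimes H^{\otimes J})^G$ is the free $\Lambda[\sigma_j]$-module on the restrictions of the $\kappa_P$.
\end{Lem}
\begin{proof}
Apply Theorem~\ref{thm:input} with $N=w+2$ and $\ell=6w$. Let $B'$ and $X'$ be the homotopy fibers of $BG\to\mathcal K$ and $X\to\mathcal K$. There is a fibration $T\to X'\to B'$. The null-homotopy gives $X'\simeq X\times\Omega\mathcal K$, and the $\sigma_j$ are restricted from the second factor. In particular they are $G$-invariant.

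Let $V$ be a sum of summands of tensor powers of $H$ of order at most $6w$. By (4), the spectral sequence of $\Omega\mathcal K\to B'\to BG$ with coefficients in $V$ is, in our range, the Koszul complex of the $x_j$ tensored with $V^G$. Hence $H^p(B';V)=0$ for $0<p\leq w+1$. By (2) this applies to $V=H^q(T)\otimes H^{\otimes J}$ for $q\leq w$. The spectral sequence of $T\to X'\to B'$ therefore shows that restriction is an isomorphism
\[ H^*(X;H^{\otimes J})\otimes\Lambda[\sigma_j]=H^*(X';H^{\otimes J})\longrightarrow (H^*(T)\otimes H^{\otimes J})^G \]
in degrees at most $w$. Now use (3).
\end{proof}

\subsection{The cube}\label{ss:cube}

Write points of $\R^d=\R^2\times\R^{d-2}$ as $x=(x',x'')$. Put $L=4w+10$ and choose distinct unit vectors $p_1,\ldots,p_r\in\R^2$. Take $R>3L$ so large that the caps
\[ O_s=\{z\in\R^2\mid |z|\leq R,\ z\cdot p_s\geq R-2L\} \]
are pairwise disjoint. The sets
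\[ U_S=\{z\in\R^2\mid |z|<R\}\setminus\bigcup_{s\notin S}O_s \]
are open and convex, and $U_S\cap U_{S'}=U_{S\cap S'}$.

Let $M$ be obtained from $\R^d$ by taking a connected sum with $(S^k\times S^k)^{\#g}$ inside the unit ball about each point $q_s=((R-L)p_s,0)$. Choose a smooth map $c=(c',c'')\colon M\to\R^d$ that is the identity outside these $r$ regions and sends each of them into the closed unit ball it replaced. Let $N_s$ be the preimage of the open ball of radius $2$ about $q_s$, and put
\[ W_S=\{x\in M\mid |c(x)|<R,\ c'(x)\in U_S\}. \]
This is the interior of a copy of $W_{g|S|,1}$, and it contains $N_s$ for $s\in S$. Moreover,
\begin{equation}\label{eq:far}
\dist(c'(x),U_S)>4w+8\qquad (x\in N_s,\ s\notin S).
\end{equation}
Put $H_s=H^k_c(N_s)$ and $H_S=\bigoplus_{s\in S}H_s=H^k_c(W_S)=H^k(W_S)$. Fix an oriented framing $\tau$ of $M$ that is Euclidean near the origin.

Let $\mathcal G_S$ be the simplicial group of smooth families of diffeomorphisms of $M$ supported in a compact subset of $W_S$. Let $\mathcal F_S$ be the simplicial set of smooth families of framings that equal $\tau$ outside a compact subset of $W_S$. Let $X_S$ be the simplicial Borel construction of the action of $\mathcal G_S$ on $\mathcal F_S$. Define $T_S\subset X_S$ to consist of the simplices whose vertices are all the base point and whose edges act trivially on $H_S$. This is a model of the framed Torelli space, and
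\[ T_S\cap T_{S'}=T_{S\cap S'}\subset T_{[r]}. \]
A $p$-simplex of $T_S$ carries a framed $M$-bundle $E\to\Delta^p$, trivialized outside a compact subset of $W_S$, compatibly with the simplicial operators. A subset of $M$ that contains $W_S$ or is disjoint from it defines a subbundle, which we denote by the same letter.

\subsection{Multiple disjunction}

\begin{Thm}[{Goodwillie--Klein \cite[Theorem~B]{GK}}]\label{thm:GK}
Let $Q_1,\ldots,Q_r$, $r\geq 2$, be compact manifold triads, with the $\partial_0Q_s$ disjointly embedded in the boundary of a $d$-manifold $W$, $d\geq 4$. Suppose that $Q_s$ has handle dimension at most $e_s$ relative to $\partial_0Q_s$. Then the $r$-cube of spaces $\Emb_{\partial_0}(\bigsqcup_{s\in J}Q_s,W)$, $J\subset[r]$, is $(3-d+\sum_s(d-e_s-2))$-cartesian.
\end{Thm}

\begin{proof}[Proof of Theorem~\ref{thm:disj}]
Let $W$ be the closure of $W_{[r]}$, and let $Q_s\subset W$ be the part lying over $O_s$. It is obtained from a collar on the disk $Q_s\cap\partial W$ by attaching $2g$ handles of index $k$. Restriction gives fiber sequences, natural in $S$,
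\[ \mathcal G_S\to\mathcal G_{[r]}\to\Emb_{\partial_0}\Bigl(\bigsqcup_{s\notin S}Q_s,W\Bigr),\qquad
\mathcal F_S\to\mathcal F_{[r]}\to\prod_{s\notin S}\mathrm{Fr}_{\partial_0}(Q_s), \]
where $\mathrm{Fr}_{\partial_0}$ denotes framings fixed on $\partial_0Q_s$. Constant cubes and cubes of products are cartesian for $r\geq 2$. Hence $\mathcal F_\bullet$ is cartesian, and the total homotopy fiber of $\mathcal G_\bullet$ is the loop space of that of the cube of embeddings. By Theorem~\ref{thm:GK}, it is $(\lambda-2)$-connected.

Since $\Omega X_S$ is the homotopy fiber of $\mathcal G_S\to\mathcal F_S$, the total homotopy fiber of $\Omega X_\bullet$ is $(\lambda-2)$-connected too. This proves the assertion for $X_\bullet$. It follows for $T_\bullet$ because $\Omega^2T_S\simeq\Omega^2X_S$ naturally.
\end{proof}

\section{Graphs with legs}\label{s:graphs}

Let $H$ be a finite-dimensional vector space placed in degree $k$, and let $\beta\in H\otimes H$ be graded symmetric. For $H=H_S$ we take $\beta$ to be the intersection form, multiplied by a sign that depends only on $k$ and is fixed in Lemma~\ref{lem:fiber}.

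We consider finite graphs that may have loops, multiple edges, and \emph{legs}, that is, unpaired half-edges. Every vertex has valence at least $3$, counting legs. Each leg is labelled by an element of $H$. We give edges degree $d-1$, legs degree $k$, and vertices degree $-d$.

Let $\calC(H)$ be the real span of such graphs with ordered edges and legs, modulo linearity in the labels, isomorphisms, and reordering with Koszul signs. A graph with two parallel edges is zero. Under disjoint union, $\calC(H)$ is the free graded commutative algebra on the span of the connected graphs. Define
\[ \delta\Gamma=\sum_{e\in E(\Gamma)}\pm(\Gamma/e+\Gamma^e), \]
where the sign is that of moving $e$ to the first position. Here $\Gamma/e$ is the contraction of $e$, taken to be zero if $e$ is a loop. The graph $\Gamma^e$ is obtained by cutting $e$ into two legs and labelling them by $\beta$. Operations on different edges anticommute, so $\delta^2=0$. The projections $H_{S'}\to H_S$ preserve $\beta$ and therefore induce maps of differential graded algebras.

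The \emph{weight} $\wt(\Gamma)=\sum_v(\mathrm{val}(v)-2)$ is preserved by $\delta$. We let $\calC_w(H)$ be the subalgebra generated by the connected graphs of weight at most $w$.

\begin{Lem}\label{lem:degree}
A nonempty graph $\Gamma$ has at most $\wt(\Gamma)$ vertices and at most $3\,\wt(\Gamma)$ legs, and $\deg\Gamma>\wt(\Gamma)$. If $\Gamma$ is connected and has $\ell$ legs, then $\deg\Gamma\geq (k-1)(\ell-2)+1$.
\end{Lem}
\begin{proof}
Write $V$, $E$ for the sets of vertices and edges, and $\ell$ for the number of legs. Each vertex contributes at least $1$ to the weight, so $|V|\leq\wt$ and $2|E|+\ell=\wt+2|V|\leq 3\,\wt$. Hence $\deg\Gamma=k\,\wt-|E|\geq(k-\frac32)\wt>\wt$. If $\Gamma$ is connected with first Betti number $b$, then $\wt=2b-2+\ell$ and $|E|\leq\wt+b-1$. This gives $\deg\Gamma\geq(k-1)(\ell-2)+(2k-3)b+1$.
\end{proof}

In particular, $\calC_w(H)$ and $\calC(H)$ agree in degrees at most $w+1$. A connected graph without legs has degree $(2k-3)n+m$, and the connected part of $\calC(0)$ is the complex dual to $\GC\otimes\R$.

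A \emph{corolla} is a graph with one vertex and no edges. It is a cocycle. Let $P$ be a partition of $J$ into blocks of size at least $2$. Define $\Gamma_P\in\calC(H)\otimes H^{\otimes J}$ as a product over the blocks. A block of size $2$ contributes $\beta$. A larger block contributes a corolla, each of whose legs is paired by a copy of $\beta$ with one element of the block.

\begin{Lem}[{cf.\ \cite{FNW}}]\label{lem:graph-stable}
Let $\beta$ be nondegenerate with isometry group $\bG$, and let $\dim H>6w$. For $|J|\leq 3w$, the $\Gamma_P$ form a basis of $(H^*(\calC(H))\otimes H^{\otimes J})^{\bG}$ in degrees at most $w$. In these degrees $H^*(\calC(H))$ is spanned by products of corollas.
\end{Lem}
\begin{proof}
It suffices to work in total weight at most $w$, where graphs have at most $3w$ legs. By the fundamental theorems of invariant theory, the invariants of $H^{\otimes\text{legs}}\otimes H^{\otimes J}$ have a basis indexed by the perfect matchings of the disjoint union of the set of legs and $J$. Draw two matched legs as a dashed edge. Then $(\calC(H)\otimes H^{\otimes J})^{\bG}$ is spanned by graphs with solid and dashed edges, in which each element of $J$ either labels a leg or is matched with another element of $J$. The differential contracts a solid edge or makes it dashed.

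Filter this complex by the number of vertices. On the associated graded complex only the second operation remains. That complex is a direct sum over the underlying graphs $\Gamma$, in which we forget which edges are dashed. The summand of $\Gamma$ is, up to a shift and a sign representation,
\[ \Bigl(\bigotimes_{e\in E(\Gamma)}(\R\xrightarrow{\ \cong\ }\R)\Bigr)_{\mathrm{Aut}\,\Gamma}. \]
It is acyclic unless $\Gamma$ has no edges. The graphs without edges are exactly the cocycles $\Gamma_P$, and they have no nontrivial automorphisms. This proves the first assertion.

The quotient of $H^{\leq w}(\calC(H))$ by the products of corollas is a sum of summands of $H^{\otimes j}$, $j\leq 3w$. By the first assertion, its tensor product with each such $H^{\otimes j}$ has no invariants. So it is zero.
\end{proof}

\section{Compatible propagators}\label{s:prop}

In this section and in \S\S\ref{ss:support}--\ref{ss:kont} we write $H=H_{[r]}$. For a finite set $V$, let $C_V(M)$ be the Axelrod--Singer compactification of the configuration space, formed along the diagonals only. It is a manifold with corners that maps properly to $M^V$. We use the same notation fiberwise. In particular, $C_2(M)$ is the real blow-up of $M\times M$ along the diagonal, and a framing identifies $\partial C_2(M)$ with $M\times S^{d-1}$.

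Let $\nu$ denote the round volume form of mass $1$ on $S^{d-1}$, and also its pullback to $\R^d\setminus\{0\}$. It is invariant under $x\mapsto-x$ because $d$ is even. Suppose we are given closed $k$-forms $\omega_a$ depending linearly on $a\in H$. Write $\beta=\sum_i a_i\otimes a_i'$ and put $\omega_\beta(x,y)=\sum_i\omega_{a_i}(x)\wedge\omega_{a_i'}(y)$. A \emph{propagator} is a $(d-1)$-form $\varphi$ on $C_2$ such that
\begin{equation}\label{eq:prop}
\varphi(x,y)=\varphi(y,x),\qquad d\varphi=\omega_\beta,\qquad \varphi|_{\partial C_2}=\nu+\eta,
\end{equation}
where $\eta$ is pulled back from the diagonal. It follows that $d\eta=\omega_\beta(x,x)$.

\subsection{A propagator on one fiber}

Fix a smooth function $\chi\colon\R\to[0,1]$ that is $1$ near $(-\infty,0]$ and $0$ near $[1,\infty)$. For a smooth function $f$ on a Euclidean space that is a nondecreasing function of $|x|$, put
\[ \Pi_f(x,y)=\bigl(\chi(f(y)-f(x))\,x,\ \chi(f(x)-f(y))\,y\bigr). \]
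This map moves only the point nearer to the origin, and moves it toward the origin. It is the identity near the diagonal, preserves the complement of the diagonal, and commutes with exchanging the points. It equals $(x,0)$ when $f(x)\geq f(y)+1$.

Choose such a function $h$ on $\R^{d-2}$ that vanishes exactly for $|x''|\leq R$ and is unbounded. We regard it as a function on $M$ by means of $c''$. It vanishes on $W_{[r]}$, so it is defined on all our bundles. On $\{h>0\}\times\R^2$ define the closed form
\[ \theta(x,z)=\nu\bigl(x'-z,\ \chi(|x'-z|^2)\,x''\bigr). \]
It vanishes for $|x'-z|\geq 1$, because there the argument of $\nu$ lies in $\R^2$.

\begin{Lem}\label{lem:fiber}
Choose closed representatives $\omega^0_a$ of the classes $a\in H$, depending linearly on $a$ and compactly supported in $N_s$ for $a\in H_s$. There are a propagator $\varphi^0$ on $C_2(M)$ and a smooth map $\rho^0\colon M\to\R^2$ with the following properties.
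\begin{enumerate}
\item The map $\rho^0$ equals $c'$ outside the unit ball about the origin, and sends that ball into the unit disk.
\item We have $\varphi^0(x,y)=0$ if $|\rho^0(x)-\rho^0(y)|\geq 4$, and $\varphi^0(x,y)=\theta(x,\rho^0(y))$ if $h(x)\geq h(y)+1$.
\item There are small closed balls $B_0\subset B_1$ about the origin, on which $\tau$ is Euclidean, and a smooth function $f$ on $M$, as follows. It vanishes exactly on $B_0$, is a nondecreasing function of $|x|$ on $B_1$, and equals $w+3$ outside $B_1$. On $C_2(B_1)$ we have $\varphi^0=\Pi_f^*\nu(x-y)$. Where $f(x)\geq f(y)+1$, the form $\varphi^0(x,y)$ is pulled back from the variable $x$. Finally, $\rho^0=0$ on $B_0$.
\end{enumerate}
\end{Lem}
\begin{proof}
\emph{Step 1: the differential.} Let $u(x,y)$ be the first component of $\Pi_h(x'',y'')$ minus the second. On $C_2(\R^d)$ put
\[ \psi(x,y)=\nu\bigl(x'-y',\ \chi(|x'-y'|^2)\,u(x,y)\bigr). \]
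The argument of $\nu$ is nonzero off the diagonal and equals $x-y$ near it. So $\psi$ is smooth, closed and symmetric. It vanishes if $|x'-y'|\geq 1$, and it equals $\theta(x,y')$ if $h(x)\geq h(y)+1$.

The pullback $(c\times c)^*\psi$ is defined outside a compact subset of $\bigsqcup_sC_2(N_s)$. Cut it off to obtain a form $\varphi_1$ on $C_2(M)$ such that $d\varphi_1$ has compact support in $\bigsqcup_sC_2(N_s)$. Since $N_s$ has the homotopy type of a wedge of $k$-spheres, the map $H_d(N_s\times N_s)\to H_d(N_s\times N_s,\text{diagonal})$ is an isomorphism. By Poincar\'e--Lefschetz duality, so is
\[ H_s\otimes H_s=H^d_c(N_s\times N_s)\longrightarrow H^d_c(C_2(N_s)). \]
After adding a form with compact support in $\bigsqcup_sC_2(N_s)$, we may therefore assume that $d\varphi_1=\omega^0_{\beta'}$ for some $\beta'\in\bigoplus_sH_s\otimes H_s$.

\emph{Step 2: the boundary value.} Near the origin, $\omega^0_{\beta'}$ vanishes and $\varphi_1=\nu(x-y)$. As $M$ has the homotopy type of a wedge of $k$-spheres,
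\[ H^d(M,\{0\})=0,\qquad H^{d-1}((M,\{0\})\times S^{d-1})=0. \]
Hence there are forms $\eta^0$ on $M$ and $\xi$ on $\partial C_2(M)$, both vanishing over a neighborhood of the origin, with
\[ d\eta^0=\omega^0_{\beta'}(x,x),\qquad \varphi_1|_{\partial C_2}-\nu-\eta^0=d\xi. \]
Extend $\xi$ to $C_2(M)$ so that it vanishes when both points are near the origin and is supported where $|c'(x)-c'(y)|<1$ and $|h(x)-h(y)|<1$. Put $\varphi_2=\varphi_1-d\xi$.

For two transverse $k$-spheres in $M$, apply Stokes' theorem to the closure in $C_2(M)$ of the off-diagonal part of their product. It shows that $\beta'$ evaluates on them to their intersection number, times a sign depending only on $k$. We fix the sign of $\beta$ so that $\beta=\beta'$. Then $\omega^0_\beta$ is symmetric, and averaging $\varphi_2$ over the exchange of the points gives a propagator $\varphi_3$. It agrees with $(c\times c)^*\psi$ when $|c'(x)-c'(y)|\geq4$, when $|h(x)-h(y)|\geq 1$, and when both points are near the origin. So it satisfies (2) with $c'$ in place of $\rho^0$.

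\emph{Step 3: normalization at the origin.} Choose $B_1$ of radius less than $1$ so that $\varphi_3=\nu(x-y)$ on $C_2(B_1)$ and $\tau$ is Euclidean on $B_1$. Choose $B_0$ and $f$ as in (3). The formula for $\Pi_f$ only rescales points of $B_1$, so it defines a self-map of $C_2(M)$. Put
\[ \varphi^0=\Pi_f^*\varphi_3,\qquad \rho^0(y)=c'\bigl(\chi(w+3-f(y))\,y\bigr). \]
The forms $\omega^0_a$ vanish on $B_1$, so $\varphi^0$ is a propagator. Properties (1) and (3) are immediate. In both cases of (2), one of the points lies outside $B_1$, and $\Pi_f$ rescales the other point exactly as in the definition of $\rho^0$. Hence (2) follows from the same property of $\varphi_3$.
\end{proof}

\subsection{Propagators over the cube}

Put
\[ W_S^+=\{x\in M\mid \dist(\rho^0(x),U_S)<5,\ h(x)<2\}. \]
This is the preimage under $c$ of an open convex set. It contains $W_S$ and, by \eqref{eq:far}, is disjoint from $N_s$ for $s\notin S$. So $W_S^+$ is diffeomorphic to $W_S$, and $H^j_c(W_S^+)=0$ for $j<k$.

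\begin{Def}\label{def:adm}
Let $E\to\Delta^p$ be the bundle over a simplex of $T_S$. Consider a triple consisting of a smooth map $\rho\colon E\to\R^2$, closed $k$-forms $\omega_a$ on $E$ depending linearly on $a\in H$, and a propagator $\varphi$ on $C_2(E)$. It is \emph{$S$-admissible} if the following hold.
\begin{enumerate}
\item Outside a compact subset of $W_S$ we have $\rho=\rho^0$ and $\omega_a=\omega^0_a$. Moreover $\rho(W_S)\subset U_S$, and $\omega_a$ vanishes on $W_S$ for $a\in H_s$, $s\notin S$.
\item There is a compact set $K$ with $W_S\subset K\subset W_S^+$ such that, whenever $x\notin K$,
\begin{itemize}
\item[(a)] $\varphi(x,y)=0$ if $|\rho(x)-\rho(y)|\geq 4$;
\item[(b)] $\varphi(x,y)=\theta(x,\rho(y))$ if $h(x)\geq h(y)+1$;
\item[(c)] $\varphi(x,y)=\varphi^0(x,y)$ if $y\notin W_S$.
\end{itemize}
\end{enumerate}
\end{Def}

An $S$-admissible triple is $S'$-admissible for every $S'\supset S$. The triple $(\rho^0,\omega^0,\varphi^0)$ over the vertex is $\emptyset$-admissible.

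\begin{Prop}\label{prop:exist}
One can choose triples over all simplices of $T_{[r]}$, compatible with the simplicial operators and equal to $(\rho^0,\omega^0,\varphi^0)$ over the vertex, so that the triple over each simplex of $T_S$ is $S$-admissible. Any such choice over a nonempty simplicial subset extends to $T_{[r]}$.
\end{Prop}
\begin{proof}
We proceed by induction on the nondegenerate simplices, and use pullbacks over the degenerate ones. Take a $p$-simplex with $p\geq1$, and let $S$ be the smallest set such that it belongs to $T_S$. We must extend an $S$-admissible triple given over $\partial\Delta^p$. Choose a trivialization $E=\Delta^p\times M$ that agrees with the given one outside a compact subset of $W_S$. We use the standard fact that smooth forms on the faces of a manifold with corners extend if they agree on intersections.

\emph{The map $\rho$.} Extend $\rho$ so that $\rho-\rho^0$ has compact support in $\Delta^p\times W_S$. By compactness, the extension sends $W_S$ into $U_S$ over a neighborhood of $\partial\Delta^p$. Interpolate linearly between it and $\rho^0$ within that neighborhood. This gives the required map because $U_S$ is convex.

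\emph{The forms $\omega_a$.} For $a\in H_s$ with $s\notin S$, take $\omega_a=\omega^0_a$. For $a$ in a basis of $H_S$, the obstruction to a closed extension with compact support in $W_S$ lies in
\[ H^{k+1}_c((\Delta^p,\partial\Delta^p)\times W_S)=H_c^{k+1-p}(W_S). \]
This group is zero for $p\geq 2$. For $p=1$ the obstruction is the difference between $a$ and its image under the monodromy, which is zero by the definition of $T_S$.

\emph{The propagator.} Let $K_S\subset W_S^+$ be the compact set where $\dist(\rho^0,U_S)\leq 4$ and $h\leq 1$, and suppose that $x\notin K_S$. If $y\notin W_S$, then (c) prescribes $\varphi(x,y)$. If $y\in W_S$, then $h(y)=0$ and $\rho(y)\in U_S$, so (a) or (b) prescribes it. These prescriptions agree where they overlap, by Lemma~\ref{lem:fiber}(2) and the vanishing of $\theta(x,z)$ for $|x'-z|\geq1$. They fit together smoothly, since $\rho=\rho^0$ outside a compact subset of $W_S$. By symmetry they define a form $\varphi^S$ on the complement of $C_2(K_S)$.

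We have $d\varphi^S=\omega_\beta$. This is clear when neither point is in $W_S$. If $x\notin K_S$ and $y\in W_S$, then $\varphi^S$ is closed, and $\omega_\beta(x,y)=0$ because $\beta\in\bigoplus_sH_s\otimes H_s$. Indeed, the forms belonging to $s\in S$ vanish at $x$, and the others vanish at $y$.

Extend the given $\eta$ to a form $\eta_1$ that equals $\eta^0$ outside a compact subset of $W_S^+$. Then extend the given $\varphi$ to a form $\varphi_1$ that restricts to $\nu+\eta_1$ on $\partial C_2(E)$ and equals $\varphi^S$ outside a compact subset of $C_2(W_S^+)$.

Let $\mathcal D$ be the complex of compactly supported forms on $\Delta^p\times C_2(W_S^+)$ that restrict to zero over $\partial\Delta^p$ and whose restriction to $\Delta^p\times\partial C_2(W_S^+)$ is pulled back from $\Delta^p\times W_S^+$. Then $\omega_\beta-d\varphi_1$ is a cocycle of degree $d$ in $\mathcal D$. Restriction to the diagonal maps $\mathcal D$ onto the compactly supported forms on $(\Delta^p,\partial\Delta^p)\times W_S^+$. Its kernel computes the compactly supported cohomology of the product of the open simplex and the space of pairs of distinct points. The same two statements hold for the compactly supported forms on $(\Delta^p,\partial\Delta^p)\times W_S^+\times W_S^+$, which map to $\mathcal D$ by pullback. The five lemma gives
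\[ H^d(\mathcal D)\cong H_c^{d-p}(W_S^+\times W_S^+)=0, \]
since $d-p<2k$. So $\omega_\beta-d\varphi_1=d\zeta$ for some $\zeta\in\mathcal D$. The symmetrization of $\varphi_1+\zeta$ is the required propagator.
\end{proof}

\section{Configuration space integrals}\label{s:int}

\subsection{Supports of the integrands}\label{ss:support}

Fix triples as in Proposition~\ref{prop:exist}. For a connected labelled graph $\Gamma$ with vertex set $V$, define a form on $C_V(E)$ by
\[ \alpha_\Gamma=\bigwedge_{e\in E(\Gamma)}\varphi_e\wedge\bigwedge_{\text{legs }l}\omega_{a_l}. \]
Here $\varphi_e$ is the pullback of $\varphi$ by the two endpoints of $e$, or the pullback of $\eta$ by its vertex if $e$ is a loop. The form $\omega_{a_l}$ is pulled back by the vertex of the leg $l$.

\begin{Lem}\label{lem:support}
Put $v=|V|$. Over a simplex of $T_S$, the form $\alpha_\Gamma$ vanishes at every configuration containing a point $x$ with $h(x)>v+2$ or $\dist(\rho(x),U_S)>4v+5$.
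\end{Lem}
\begin{proof}
By continuity it suffices to consider configurations of distinct points. We begin with a degree count. Let $A\subset V$ be a nonempty set of vertices whose points lie outside $W_S^+$. Suppose that, at our configuration, the form of each edge with exactly one end $x$ in $A$ is pulled back from $M\times\R^2$ by $(x,\rho(y))$. Let $\mathcal I$ be the ideal in the exterior algebra at this configuration generated by the covectors pulled back from $M^A$. Then $\mathcal I^{d|A|+1}=0$.

By Definition~\ref{def:adm}, an edge or loop with both ends in $A$ contributes an element of $\mathcal I^{d-1}$. An edge with one end in $A$ contributes an element of $\mathcal I^{d-3}$, and a leg at $A$ contributes an element of $\mathcal I^k$. Since $d\geq6$, each half-edge at $A$ accounts for an exponent of at least $(d-1)/2$. There are at least $3|A|$ such half-edges, and $\frac32(d-1)|A|>d|A|$. Hence $\alpha_\Gamma=0$ at this configuration.

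Suppose now that some point has $h>v+2$. One of the $v$ intervals $(j,j+1)$, $2\leq j\leq v+1$, contains the value of $h$ at none of the other $v-1$ points. Let $A$ be the set of vertices where $h\geq j+1$. By Definition~\ref{def:adm}(2)(b), the degree count applies.

Suppose finally that some point has $\dist(\rho,U_S)>4v+5$ and that $\alpha_\Gamma\neq0$. By (2)(a), the value of $\rho$ changes by less than $4$ along any edge with an end outside $W_S^+$. Since $\Gamma$ is connected, induction along paths of length at most $v-1$ shows that all points lie outside $W_S^+$. The degree count with $A=V$ gives a contradiction.
\end{proof}

Thus $\alpha_\Gamma$ has compact support. We define $I(\Gamma)\in A^*(T_{[r]})$ by integrating it along the fibers of $C_V(E)\to\Delta^p$, and extend $I$ multiplicatively. The fibers have even dimension and $\varphi$ is symmetric. So no ordering of the vertices or direction of the edges is needed, and $I$ is well defined on $\calC(H)$. By Fubini's theorem, the same integral formula holds for disconnected graphs.

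\subsection{The map of cubes}

\begin{Lem}\label{lem:stokes}
We have $dI(\Gamma)=I(\delta\Gamma)$.
\end{Lem}
\begin{proof}
We may assume that $\Gamma$ is connected and has no parallel edges. By Stokes' theorem, $dI(\Gamma)$ is the fiber integral of $d\alpha_\Gamma$ minus the integral of $\alpha_\Gamma$ over the fiberwise boundary. By \eqref{eq:prop}, the first term is $\sum_e\pm I(\Gamma^e)$. There are no faces at infinity, by Lemma~\ref{lem:support}.

Consider the face where the vertices of a subset $A$ collide, $|A|\geq2$. By means of the framing, its interior is the product of two spaces. The first is the space $F_A$ of configurations of $A$ in $\R^d$ modulo translation and scaling, of dimension $d|A|-d-1$. The second is the fiberwise configuration space of $V/A$. On this face, an edge joining two vertices of $A$ contributes $\nu_e+\eta$. The form $\eta$ and all other factors come from the second space. Expanding the product, we are led to the integrals $\int_{F_A}\bigwedge_{e\in E(\Gamma')}\nu_e$ for loop-free subgraphs $\Gamma'$ with vertex set $A$.

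For $|A|\geq3$ these integrals vanish, by Kontsevich's argument (\cite{Kon}), which we recall. If $\Gamma'$ has a vertex of valence $0$ or $1$, the integrand is pulled back from a space of smaller dimension. Suppose it has a bivalent vertex $x$ with neighbors $y$ and $z$. The involution $x\mapsto y+z-x$ is defined almost everywhere, preserves orientation, and exchanges two forms of odd degree. So the integral is zero. If all valences are at least $3$, the degree of the integrand exceeds $d|A|$.

For $|A|=2$ the integral is nonzero only if $\Gamma'$ is a single edge $e$. The boundary orientation of the sphere $F_A$ is opposite to the standard one, so this face contributes $\pm I(\Gamma/e)$ to $dI(\Gamma)$, with the sign in the definition of $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:integrals}, except for {\rm(2)}]
Let $\Gamma$ be a connected graph of weight at most $w$ with a leg labelled by $a\in H_s$, where $s\notin S$. It has at most $w$ vertices. Over $T_S$, the form $\omega_a$ is supported in $N_s$. By \eqref{eq:far} and Lemma~\ref{lem:support}, the form $\alpha_\Gamma$ vanishes identically there. Such graphs generate the kernel of $\calC_w(H)\to\calC_w(H_S)$. Hence the restriction of $I$ to $T_S$ factors through a map $I_S$ on $\calC_w(H_S)$, and these maps commute with all restrictions.

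For $a\in H_S$, the form $\omega_a$ has compact support in $W_S$ and represents $a$ on the fiber. It therefore represents $\epsilon_a$, which proves (1).
\end{proof}

\subsection{Comparison with Kontsevich's classes}\label{ss:kont}

We recall the usual definition (\cite{Kon}, \cite[\S2]{Wa}). A framed disk bundle is extended to an $\R^d$-bundle, and its configuration spaces are compactified at infinity as well. One takes a closed $(d-1)$-form on the two-point space whose boundary value is the pullback of $\nu$ by the Gauss map. The integrals of products of this form over the edges define a chain map on graphs without loops, and its effect on cohomology is independent of the form. The graphs without loops span a subcomplex of the dual of $\GC$ with the same cohomology (\cite[Proposition~3.4]{Wi}).

\begin{proof}[Proof of Theorem~\ref{thm:integrals}{\rm(2)}]
Let $T_0\subset T_\emptyset$ be defined like $T_\emptyset$, but with supports in the interior of $B_0$. This inclusion is a weak equivalence. We choose the triples over $T_0$ first, and then extend them by Proposition~\ref{prop:exist}.

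The simplices of $T_0$ also carry $\R^d$-bundles. Regard $f$ as a function on $\R^d$ that is constant outside $B_1$. The form $\Pi_f^*\nu(x-y)$ is smooth on the compactified two-point space of $\R^d$ and has the standard boundary values. It does not depend on $y$ when $y\in B_0$ and $f(x)\geq1$. So it is defined on each bundle outside $C_2(\{f\leq1\})$.

Let $B$ be the open ball $\{f<2\}$. Simplex by simplex, we choose a closed symmetric form $\varphi^{\mathrm{Kon}}$ with the standard boundary values that agrees with $\Pi_f^*\nu(x-y)$ over the vertex and outside a compact subset of $C_2(B)$. The obstruction over a $p$-simplex lies in $H_c^{d-p}(B\times B\setminus\text{diagonal})$. This group vanishes, since the compactly supported cohomology of that space lies in degrees $d+1$ and $2d$. The form $\varphi^{\mathrm{Kon}}$ computes Kontsevich's classes on $T_0$.

On the $M$-bundles over $T_0$, take $\rho=\rho^0$ and $\omega=\omega^0$. Let $\varphi$ be $\varphi^{\mathrm{Kon}}$ on $C_2(B_1)$ and $\varphi^0$ elsewhere. By Lemma~\ref{lem:fiber}(3), this is a well-defined $\emptyset$-admissible triple.

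Both $\varphi$ and $\varphi^{\mathrm{Kon}}$ are pulled back from the fiber when $f(x),f(y)\geq2$. Both are pulled back from the variable $x$ when $f(x)\geq\max\{2,f(y)+1\}$. So the argument of Lemma~\ref{lem:support}, with $f$ in place of $h$, applies to both integrands of a graph without legs or loops that has $v\leq w$ vertices. It shows that they vanish if some point has $f>v+2$. The remaining configurations lie in $B_1$, where the integrands coincide.
\end{proof}

\subsection{The stable comparison}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Define the classes $\sigma_j$ on $T_{[r]}$ as in \S\ref{ss:stable}, and choose closed forms representing them. The $x_j$ are compatible with stabilization. So the restrictions of the $\sigma_j$ to $T_S$ are the classes associated with the restricted null-homotopy, and Lemma~\ref{lem:torelli} applies to every $T_S$ with $S\neq\emptyset$.

Fix such an $S$, with groups $G\subset\bG$, and work in degrees at most $w$. By Lemma~\ref{lem:graph-stable}, the algebra $H^*(\calM_S)$ is generated by corollas and the $\sigma_j$. The corollas are sent to the equivariant classes $\kappa(a_1,\ldots,a_j)$, and the $\sigma_j$ are invariant. Hence $H^*(\calM_S)\to H^*(T_S)$ is $G$-equivariant.

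Tensor this map with $H_S^{\otimes J}$, where $|J|\leq3w$, and take $G$-invariants. By Borel density, the Zariski closure of $G$ contains the identity component of $\bG$. So for $g$ large, $G$ and $\bG$ have the same invariants in the tensor powers that occur. The class $\Gamma_P$ is sent to $\pm\kappa_P$. By Lemmas~\ref{lem:graph-stable} and~\ref{lem:torelli}, the map on invariants is an isomorphism.

By Lemma~\ref{lem:degree} and Theorem~\ref{thm:input}(2), both $H^*(\calM_S)$ and $H^*(T_S)$ are sums of irreducible summands of $H_S^{\otimes j}$ with $j\leq3w$. The map between them is therefore an isomorphism.
\end{proof}

\section{From the cube to the disk: Proof of Theorem~\ref{thm:main}}\label{s:proof}

\subsection{Realization of the graph algebras}

Cutting an edge of a connected graph leaves at most two components. So the differential of a generator of $\calM_S$ has only linear and quadratic terms. Thus $\calM_S$ is the Chevalley--Eilenberg algebra of a finite-dimensional differential graded Lie algebra $\frg_S$. A generator of degree $j$ is dual to an element of homological degree $j-1\geq0$. The Lie algebra is nilpotent, because the bracket adds weights and the elements dual to the $\sigma_j$ are central. The maps of the cube are inclusions $\frg_S\subset\frg_{S'}$.

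For such a Lie algebra $\frg$, let $Y(\frg)$ be the simplicial set of Maurer--Cartan elements of $\frg\otimes A^*(\Delta^\bullet)$. It is the Sullivan realization of the Chevalley--Eilenberg algebra, and $\pi_jY(\frg)=H_{j-1}(\frg)$ for $j\geq 2$. Let $\calZ(\frg)$ be the simplicial vector space of cycles of degree $0$ in $\frg\otimes A^*(\Delta^\bullet)$. The functor $\calZ$ is defined on all chain complexes, preserves finite homotopy limits, and satisfies $\pi_j\calZ(\frg)=H_j(\frg)$ for $j\geq0$. We use two standard facts.

\begin{Lem}\label{lem:rht}
\begin{enumerate}
\item There is a natural weak equivalence $\Omega Y(\frg)\simeq\calZ(\frg)$, which is $\R$-linear on homotopy groups of positive degree.
\item Let $T$ be a connected nilpotent simplicial set with finite Betti numbers. Suppose that a map from the Chevalley--Eilenberg algebra of $\frg$ to $A^*(T)$ is an isomorphism on cohomology in degrees at most $w$. Then its adjoint $T\to Y(\frg)$ induces isomorphisms $\pi_j(T)\otimes\R\to\pi_jY(\frg)$ for $2\leq j<w$.
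\end{enumerate}
\end{Lem}
\begin{proof}
The gauge group $\exp(\frg\otimes A^*(\Delta^\bullet))_0$ is contractible. It acts transitively on $Y(\frg)$ in each simplicial degree, and the stabilizer of $0$ is $\exp\calZ(\frg)$ (\cite{Hin,Ber}). This gives a natural principal fibration with contractible total space. Its connecting map is, up to sign, the identification $\pi_jY(\frg)=H_{j-1}(\frg)$, which proves (1). Part (2) is Sullivan's theorem (\cite{Su,BG}), tensored with $\R$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $i\geq2$. Since $k\geq3$, we can choose $r\geq2$ with $\lambda=r(k-2)-2k+3>i$. Put $w=i+r$, and take $g$ as in Theorem~\ref{thm:stable}. The maps $\calM_S\to A^*(T_S)$ are adjoint to a map of pointed cubes $T_S\to Y_S:=Y(\frg_S)$. Write $\widehat T$ and $\widehat Y$ for the homotopy limits over the nonempty $S$. We will show that three maps in the commutative square
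\begin{equation}\label{eq:square}
\begin{array}{ccc}
\pi_i(T_\emptyset)\otimes\R & \longrightarrow & \pi_i(Y_\emptyset)\\
\downarrow & & \downarrow\\
\pi_i(\widehat T)\otimes\R & \longrightarrow & \pi_i(\widehat Y)
\end{array}
\end{equation}
are isomorphisms. By Lemma~\ref{lem:rht}(1), the cube $\Omega Y_\bullet$ is equivalent to the cube $\calZ(\frg_\bullet)$ of simplicial vector spaces. So the homotopy groups in degrees at least $2$ of all homotopy limits formed from $Y_\bullet$ are real vector spaces, and their Mayer--Vietoris sequences are linear.

\emph{The left map} is an isomorphism by Theorem~\ref{thm:disj}.

\emph{The bottom map.} For $S\neq\emptyset$, the map $\pi_j(T_S)\otimes\R\to\pi_j(Y_S)$ is an isomorphism for $2\leq j<w$. This follows from Theorems~\ref{thm:stable} and~\ref{thm:input}(1) and Lemma~\ref{lem:rht}(2). The space $\widehat T$ is the homotopy pullback of
\[ \holim_{\emptyset\neq S\subset[r-1]}T_S\longrightarrow\holim_{\emptyset\neq S\subset[r-1]}T_{S\cup\{r\}}\longleftarrow T_{\{r\}}, \]
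and similarly for $\widehat Y$. The five lemma for $\pi_j$ of a homotopy pullback uses only $\pi_j$ and $\pi_{j+1}$ of its three terms. By induction on the dimension of the cube, $\pi_j(\widehat T)\otimes\R\to\pi_j(\widehat Y)$ is an isomorphism for $2\leq j\leq w-r=i$.

\emph{The right map.} Sort graphs by the set of indices $s$ for which some leg is labelled by $H_s$. This writes $\frg_S$, as a graded vector space, in the form $\bigoplus_{S'\subset S}\frg^{S'}$, compatibly with the inclusions. Hence the total cofiber of the cube of complexes $\frg_\bullet$ is $\frg_{[r]}/\sum_s\frg_{[r]\setminus\{s\}}$. It is dual to a space of connected graphs with at least $r$ legs. By Lemma~\ref{lem:degree}, it lies in homological degrees at least $(k-1)(r-2)$. The total fiber is the total cofiber shifted down by $r$, so its homology lies in degrees at least $\lambda-1$. Thus the total homotopy fiber of $\Omega Y_\bullet$ is $(\lambda-2)$-connected, and the right map is an isomorphism.

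It follows that the top map of \eqref{eq:square} is an isomorphism. The differential of $\calM_\emptyset$ is linear. Its generators are the $\sigma_j$ and the connected graphs without legs of weight at most $w$, which include all such graphs of degree at most $i+1$. Hence
\[ \pi_i(Y_\emptyset)=(\calH_i\otimes\R)\oplus\begin{cases}\R & (i=4j-d-1\text{ for some }j),\\ 0&(\text{otherwise}).\end{cases} \]
The top map evaluates the $\sigma_j$, and the forms $I_\emptyset(\gamma)$ for graph cocycles $\gamma$, on spheres. By Theorem~\ref{thm:integrals}(2), its component in $\calH_i\otimes\R$ is $Z$. Finally, $-d-1\equiv2k-1\pmod4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unframed}]
Forgetting the framing gives a fibration over $B\Diff_\partial(D^d)$ with fiber $\Omega^dSO(d)$. Morlet's equivalence $B\Diff^\fr_\partial(D^d)\simeq\Omega^d_0\Top(d)$ identifies the inclusion of the fiber with the map induced by $SO(d)\to\Top(d)$ (\cite{KS}; see \cite[\S1]{KRW3}). This map is injective on rational homotopy groups of degree greater than $d$. Indeed, this holds for $SO(d)\to SO$, and $\Top/O$ has finite homotopy groups. So for $i\geq2$ there is a short exact sequence of rationalized groups
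\[ 0\to\pi_{i+d}(SO(d))_\Q\to\pi_i(B\Diff^\fr_\partial(D^d))_\Q\to\pi_i(B\Diff_\partial(D^d))_\Q\to0. \]
The first group is $\Q$ if $i\equiv2k-1\pmod4$ and $i\leq2k-5$, and is zero otherwise. Now compare dimensions using Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chain}]
We have $\calH_i=0$ for $i<2$. For $i\geq 2$, choose a subspace $V_i\subset\pi_i(B\Diff^\fr_\partial(D^d))\otimes\Q$ such that $V_i\otimes\R$ is a complement of $\ker Z$. One is obtained from any basis by omitting at most one vector. By Theorem~\ref{thm:main}, there is an isomorphism $\calH_i\cong V_i$. Represent the Hurewicz images of a basis of $V_i$ by singular cycles. Compose the resulting map with a chain map $\GC\to H_*(\GC)$ that preserves the bigrading and induces the identity on homology.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wheel}]
By Willwacher's theorem (\cite[Theorem~1.1]{Wi}), we have $H_{n,m}(\GC)=0$ for $m>n-2$, and $H_{n,n-2}(\GC)$ is the weight $n+1$ part of $\mathfrak{grt}_1$. With Corollary~\ref{cor:unframed}, this gives the second assertion. For $k\geq3$, the only solution of $(2k-3)n+m=8k-10$ with $0\leq m\leq n-2$ is $(n,m)=(4,2)$. The group $H_{4,2}(\GC)$ is one-dimensional, spanned by the wheel cycle (\cite{BNM}). Since $8k-10$ is even, there is no further summand.
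\end{proof}

\section{Concluding remarks}\label{s:concluding}

Our argument does not reach dimension four, where realization in excess $0$ is known by \cite{Wa}. For $k=2$, the number $\lambda$ in Theorem~\ref{thm:disj} does not grow with $r$, and Theorem~\ref{thm:input} is not available.

\begin{Prob}
Is the map $Z$ surjective for $2k=4$?
\end{Prob}

Theorem~\ref{thm:main} shows that the bundles exist, but it does not draw them. The construction of \cite{BW} remains of interest for that reason.

\begin{Prob}
Realize all of $\calH_*$ by explicit surgeries in every even dimension $2k\geq6$.
\end{Prob}

In odd dimensions one also expects classes from the algebraic $K$-theory of $\Z$ (\cite[\S3]{RW}). We have proved nothing in that case.

\begin{Prob}
Find the analogue of Theorem~\ref{thm:stable} for odd-dimensional handlebodies, and use it to compute $\pi_*(B\Diff_\partial(D^{2k+1}))\otimes\Q$.
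\end{Prob}

\end{document}
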